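\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\chum}{ch_{\textup{um}}}
\newcommand{\chcf}{ch_{\textup{cf}}}
\newcommand{\chium}{\chi_{\textup{um}}}
\newcommand{\chicf}{\chi_{\textup{cf}}}
\newcommand{\card}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{A spectral potential for a local choice:\\
list unique-maximum coloring with polylogarithmic\\ dependence on the degree}
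\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A coloring of a hypergraph by integers is unique-maximum if the largest
color in each hyperedge appears there once. Cheilaris, Smorodinsky and
Sulovsk\'y proved that a hereditarily $k$-colorable hypergraph on $n$
vertices has such a coloring from any lists of size $O(k\log n)$. We remove
the dependence on $n$. If every vertex shares a hyperedge with at most
$\Delta$ others and $k$ is fixed, then lists of size $(\log\Delta)^{5+o(1)}$
suffice, with no further hypothesis.

In two cases we obtain the optimal exponent. For graphs it is $2$: the
choice number is $O(\chi_f\log^2\Delta)$, where $\chi_f$ is the fractional
chromatic number. Even for bipartite graphs, the previous upper bounds had
order $\Delta/\log\Delta$. For hypergraphs induced by connected planar
regions the exponent is $1$: lists of size $O(k\log\Delta)$ suffice. The main
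new tool is a rounding theorem, proved with a potential built from spectral
radii.
\end{abstract}

\section{Introduction and preliminaries}

We first fix the terminology. All graphs and hypergraphs are finite, and
colors are positive integers.

\begin{definition}
A coloring of the vertices of a hypergraph $H=(V,\E)$ is
\begin{itemize}
\item \emph{proper} if no hyperedge of size at least two is monochromatic;
\item \emph{conflict-free} (cf) if in each nonempty hyperedge some color
appears exactly once;
\item \emph{unique-maximum} (um) if in each nonempty hyperedge the largest
color appears exactly once.
\end{itemize}
The least numbers of colors in such colorings are $\chi(H)$, $\chicf(H)$ and
$\chium(H)$. The \emph{um-choice number} $\chum(H)$ is the least $\ell$ such
that, for all lists $\{L_v\}_{v\in V}$ of size at least $\ell$, some
um-coloring gives each $v$ a color from $L_v$. The numbers $ch(H)$ and
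$\chcf(H)$ are defined likewise. For graphs, the three notions agree.
\end{definition}

\begin{definition}
For $W\subseteq V$, put $H[W]=(W,\{S\cap W\mid S\in\E\})$. We call $H$
\emph{hereditarily $k$-colorable} if $\chi(H[W])\le k$ for all
$W\subseteq V$. The \emph{neighbor graph} $G(H)$ joins two vertices when some
hyperedge contains both.
\end{definition}

Throughout, $k\ge2$, $\lambda=k/(k-1)$, and $\Delta\ge3$ is an integer
bounding the maximum degree of $G(H)$. So $\Delta$ counts neighbors, not
incident hyperedges. The fractional chromatic number $\chi_f(G)$ of a graph
is the least $f$ such that some random independent set contains each vertex
with probability at least $1/f$.

\paragraph{The potential method.}
Conflict-free colorings were introduced as a model of frequency assignment
\cite{ELRS}; see the survey \cite{survey}. In that model a finite family
$\R$ of planar regions induces the hypergraph $H(\R)$ on $\R$, with one
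hyperedge for each point of the plane, formed by the regions that cover it.
Lists were brought into the subject by Cheilaris, Smorodinsky and
Sulovsk\'y, whose main theorem is the following.

\begin{theorem}[{\cite[Theorem 2.5]{CSS}}]\label{thm:css}
If $H$ is hereditarily $k$-colorable and $\sum_v\lambda^{-\card{L_v}}<1$,
then $H$ has a um-coloring from the lists $L_v$. In particular,
$\chum(H)\le\log_\lambda n+1$, where $n=\card V$.
\end{theorem}

They deduce that $\chum(H(\R))=O(\log n)$ for $n$ Jordan regions of linear
union complexity, such as discs or pseudo-discs.

\paragraph{Local bounds.}
The bound in Theorem~\ref{thm:css} grows with the whole network, even when
each antenna interferes with few others. One would like to replace $n$ by
$\Delta$. For cf-colorings of discs without lists, Alon and Smorodinsky
\cite{AS} proved the bound $O(\log^3\Delta)$, and an improvement to
$O(\log^2\Delta)$ is reported in \cite{survey}.

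In the generality of Theorem~\ref{thm:css}, the question contains a
well-known problem, because bipartite graphs are hereditarily $2$-colorable.
Alon and Krivelevich \cite{AK} conjectured that their choice number is
$O(\log\Delta)$. Yu and Yu \cite{YY} recently disproved this. The best upper
bounds that we know of still have order $\Delta/\log\Delta$; see Bradshaw,
Mohar and Stacho \cite{BMS} and the account in \cite{YY}.

\paragraph{Our results.}
The main result is a local bound under the same hypothesis on $H$ as in
Theorem~\ref{thm:css}.

\begin{theorem}\label{thm:main}
For every $k\ge2$ and $\delta>0$ there is a constant $C(k,\delta)$ such that
every hereditarily $k$-colorable hypergraph satisfies
\[
\chum(H)\le C(k,\delta)\,(\ln\Delta)^{5+\delta}.
\]
For $k=2$ we have $\chum(H)=O(\log^4\Delta)$.
\end{theorem}

We do not determine the best exponent in this generality, but it is at least
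$2$. We do determine it for graphs and for planar regions. The implied
constants in the next two theorems are absolute.

\begin{theorem}\label{thm:graphs}
Every graph $G$ of maximum degree at most $\Delta$ satisfies
$ch(G)=O(\chi_f(G)\log^2\Delta)$. The exponent $2$ cannot be lowered, even
for bipartite graphs.
\end{theorem}

\begin{theorem}\label{thm:planar}
Let $\R$ be a finite family of path-connected planar regions, each meeting
at most $\Delta$ others. If $H(\R)$ is hereditarily $k$-colorable, then
$\chum(H(\R))=O(k\log\Delta)$.
\end{theorem}

Section~\ref{sec:global} sharpens Theorem~\ref{thm:css} in its own, global,
form. Section~\ref{sec:spectral} develops the spectral potential and proves
Theorem~\ref{thm:graphs}. Section~\ref{sec:hyper} combines this method with a
counting argument to prove Theorem~\ref{thm:main}. Geometric hypergraphs are
treated in Section~\ref{sec:geom}.

\section{A sharper global potential}\label{sec:global}

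We begin by running the algorithm of \cite{CSS} with better weights. Put
\[
w(x)=\frac1{x+1}\quad(0\le x\le k-1),\qquad
w(x)=\frac{\lambda^{k-1-x}}{k}\quad(x\ge k-1).
\]
Then $w(0)=1$ and, for integers $x\ge1$,
\begin{equation}\label{eq:w}
w(x)=w(x-1)\min\Bigl\{1-\frac1k,\ \frac1{1+w(x-1)}\Bigr\}.
\end{equation}
Hence $w(x)\le\lambda^{-x}\le e^{-x/k}$, and the first inequality is strict
when $k\ge3$ and $x\ge1$.

\begin{proposition}\label{prop:global}
If $H$ is hereditarily $k$-colorable and $\sum_v w(\card{L_v})<1$, then $H$
has a um-coloring from the lists. In particular,
$\chum(H)\le k+\log_\lambda(n/k)$ for $n\ge k$.
\end{proposition}

\begin{proof}
Treat the colors in increasing order. At color $c$, let $V^c$ consist of the
uncolored vertices with $c$ in their lists. Properly $k$-color $H[V^c]$, give
$c$ to one class, and delete $c$ from all lists. If a hyperedge has two
vertices in the chosen class, then it has another in $V^c$ outside that
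class, which can only receive a larger color. So we obtain a um-coloring
unless the list of an uncolored vertex runs out.

We keep the sum of $w(\card{L_v})$ over the uncolored vertices below $1$.
Since $w(0)=1$, this suffices. For $v\in V^c$ put $a_v=w(\card{L_v}-1)$, and
let $A=\sum a_v$. Choose the class of largest $a$-weight $M$, so that
$M\ge A/k$ and $M\ge\max a_v$. Let $B$ be the contribution of the uncolored
vertices outside $V^c$. The new sum is $B+A-M$. By \eqref{eq:w}, the old sum
is at least
\[
B+A\min\Bigl\{1-\frac1k,\frac1{1+M}\Bigr\}
\ge\min\Bigl\{B+A-M,\frac{B+A}{1+M}\Bigr\}.
\]
One of the last two quantities is thus below $1$, and in either case
$B+A-M<1$.
\end{proof}

The bound is optimal up to the additive term $k$.

\begin{proposition}\label{prop:holes}
For all $n\ge k$, some hereditarily $k$-colorable hypergraph on $n$ vertices
has $\chium\ge\log_\lambda(n/k)$.
\end{proposition}

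\begin{proof}
As hyperedges on $\{1,\dots,n\}$, take all intervals with at most $k-2$
points deleted. Coloring the points of any subset $W$ cyclically with $k$
colors is proper for $H[W]$. In a um-coloring, any two points of equal color
have at least $k-1$ points of larger color between them. Thus, if $a$ points
have color larger than $c$, at most $a/(k-1)+1$ have color $c$. Adding the
color classes from the top down therefore multiplies $a+k-1$ by at most
$\lambda$ each time. With $\ell$ colors we get $n+k-1\le(k-1)\lambda^\ell$.
\end{proof}

\section{A spectral potential method for list coloring}\label{sec:spectral}

To obtain local bounds we treat all colors at once. A \emph{token} should be
thought of as a pair $(v,c)$ with $c\in L_v$, and only tokens of equal color
conflict.

\begin{definition}
A \emph{token system} is a graph $\Gamma$ of maximum degree at most $\Delta$
whose vertex set $X$ is divided into disjoint \emph{groups} $X_v$, $v\in V$,
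so that no connected component of $\Gamma$ contains two tokens of the same
group.
\end{definition}

\begin{theorem}\label{thm:round}
There is an absolute constant $C_0$ with the following property. If a token
system has a random independent set $I$ with
$\mathbb E\card{I\cap X_v}\ge C_0\ln^2\Delta$ for every $v$, then it has an
independent set that meets every group.
\end{theorem}

Here is the idea when $\Gamma$ is bipartite. As in the method of Beck and
Fiala \cite{BF}, each token has a value in $[0,1]$, and the values move while
the sum in each group stays fixed. A potential prevents adjacent tokens from
both reaching $1$. Bipartiteness gives directions in which the potential is
concave. Each of them lives on a single component, so it is almost
orthogonal to the group constraints. A dimension count then yields a concave
direction that satisfies the constraints exactly.

Fix reals $p,q\ge1$. For $t\in[0,1]^X$ and a component $K$ of $\Gamma$, let
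$B_K(t)$ be the symmetric matrix indexed by $K$ with entry $(t_xt_y)^p$ for
each edge $xy$ and zero elsewhere. Let $\rho_K(t)$ be its largest
eigenvalue. The \emph{potential} is
\[
\Phi(t)=\sum_K\rho_K(t)^q ,
\]
and the \emph{mass} of a group is $T_v=\sum_{x\in X_v}t_x$.

\begin{lemma}\label{lem:nomin}
Let $\Gamma$ be a nonempty bipartite token system without isolated tokens.
Suppose that $t\in(0,1)^X$ and that every nonempty group has mass at least
$512p^2$. Then $t$ is not a local minimum of $\Phi$ among the vectors with
the same masses.
\end{lemma}

\begin{proof}
Suppose that it is. Let $M$ be the block-diagonal matrix with blocks
$M_K=B_K(t)/\rho_K(t)$. By the Perron--Frobenius theorem, the spectrum of
$M_K$ lies in $[-1,1]$, and $1$ is a simple eigenvalue with a positive unit
eigenvector $(\varphi_x)_{x\in K}$. Since $K$ is bipartite, the spectrum is
symmetric about $0$, counting multiplicities.

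\emph{Step 1: expanding one eigenvalue.}
Fix $K$ and an orthonormal eigenbasis $e_1=\varphi,e_2,\dots$ of $M_K$, with
eigenvalues $\mu_1=1,\mu_2,\dots$. For small $h\in\mathbb R^K$, multiply each
entry $xy$ by $e^{(h_x+h_y)/2}$. With $Z=\operatorname{diag}(h)$, the matrix
becomes
\[
M_K+\tfrac12(ZM_K+M_KZ)+\tfrac18(Z^2M_K+2ZM_KZ+M_KZ^2)+O(\norm h^3).
\]
Put $y_i=\ip{Z\varphi}{e_i}$. By the second-order perturbation formula for a
simple eigenvalue, the largest eigenvalue becomes
\[
1+y_1+\frac14\sum_i(1+\mu_i)y_i^2
+\sum_{i\ge2}\frac{(1+\mu_i)^2y_i^2}{4(1-\mu_i)}+O(\norm h^3).
\]
Hence $\ln\rho_K$ changes by
\begin{equation}\label{eq:expand}
\sum_{x\in K}h_x\varphi_x^2
+\frac12\sum_{i\ge2}\frac{1+\mu_i}{1-\mu_i}\,y_i^2+O(\norm h^3).
\end{equation}

\emph{Step 2: expanding the potential.}
From now on, $(e_i,\mu_i)$ runs over the eigenbases of all the blocks
together, so each $e_i$ is supported on one component. For $x\in K$ put
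$g_x=\rho_K^{q/2}\varphi_x>0$. By \eqref{eq:expand},
$\partial\Phi/\partial t_x=2pq\,g_x^2/t_x$. At a local minimum this is
constant on each group. So, within a group, $g_x$ is proportional to
$\sqrt{t_x}$.

For $\eta\in\mathbb R^X$ consider $t_x(\sigma)=t_x(1+\sigma\eta_x/g_x)$. By
the proportionality just found, the mass of a nonempty group $X_v$ is
preserved if $\eta$ is orthogonal to the unit vector $a_v$ with entries
$\sqrt{t_x/T_v}$ on $X_v$ and zero elsewhere. Apply \eqref{eq:expand} with
\[
h_x=2p\ln(1+\sigma\eta_x/g_x)
=2p\sigma\eta_x/g_x-p\sigma^2\eta_x^2/g_x^2+O(\sigma^3).
\]
If $\eta$ is orthogonal to all $e_i$ with $\mu_i=1$, the linear term vanishes
on every component, and
\begin{equation}\label{eq:second}
\Phi(t(\sigma))-\Phi(t)=pq\,\sigma^2
\Bigl(2p\sum_{\mu_i<1}\frac{1+\mu_i}{1-\mu_i}\ip{\eta}{e_i}^2
-\norm\eta^2\Bigr)+O(\sigma^3).
\end{equation}
It remains to find such an $\eta$, orthogonal to every $a_v$, for which the
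bracket is negative.

\emph{Step 3: counting dimensions.}
Put $\alpha=1/(8p)$ and $\gamma=1/(256p^2)$. Let $F_-$ be the span of the
$e_i$ with $\mu_i\le-1+\alpha$, and $F_+$ the span of those with
$\mu_i\ge1-\alpha$. By the symmetry of the spectrum, they have the same
dimension $N\ge1$. Let $Q$ be the orthogonal projection onto
$F_-\oplus F_+$, and $P$ the orthogonal projection onto the span $U$ of the
orthonormal vectors $a_v$.

The support of $e_i$ meets each group at most once, and every squared entry
of $a_v$ is at most $1/(512p^2)$. Therefore
\[
\norm{Pe_i}^2=\sum_v\ip{a_v}{e_i}^2\le\gamma/2 .
\]
So the positive semidefinite operator $PQP$ has trace at most $N\gamma$. Let
$U_1\subseteq U$ be the span of its eigenvectors with eigenvalue greater than
$\gamma$. Then $\dim U_1<N$. The orthogonal complement $U_0$ of $U_1$ in $U$
is invariant under $PQP$, and $\norm{Qu}^2\le\gamma\norm u^2$ for
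$u\in U_0$.

Choose a unit vector $z\in F_-$ orthogonal to $U_1$. Then $Pz\in U_0$, and
$\norm{Pz}^2=\ip z{QPz}\le\sqrt\gamma\,\norm{Pz}$, so
$\norm{Pz}^2\le\gamma$. Let $u\in U_0$ solve $u-PQPu=Pz$, and put
\[
z'=u-Qu,\qquad \eta=z-z'.
\]
Then $Pz'=Pz$, so $\eta$ is orthogonal to every $a_v$. Since $z'$ is
orthogonal to $F_-\oplus F_+$, the vector $\eta$ is orthogonal to $F_+$ and
$\norm\eta\ge1$. Moreover,
\[
\norm{z'}^2=\ip u{u-PQPu}=\ip u{Pz}\le\frac{\norm{Pz}^2}{1-\gamma}\le2\gamma .
\]
The ratio $(1+\mu)/(1-\mu)$ is at most $\alpha$ for $\mu\le-1+\alpha$, and at
most $2/\alpha$ for $\mu<1-\alpha$. The bracket in \eqref{eq:second} is thus
at most $2p(\alpha+4\gamma/\alpha)-1=-1/2$, a contradiction.
\end{proof}

The lemma lets us keep almost half of every group in a bipartite system. Put
$\Lambda=2048\ln^2(2\Delta)$.

\begin{lemma}\label{lem:half}
For $0<\varepsilon\le1/2$, every bipartite token system has an independent
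set $I$ such that, for all $v$,
\[
\card{I\cap X_v}\ge(\tfrac12-\varepsilon)\card{X_v}-\Lambda\varepsilon^{-5}.
\]
\end{lemma}

\begin{algorithm}[htb]
\caption{Halve($\Gamma,\varepsilon$): select almost half of every group}
\label{alg:half}
\begin{algorithmic}
\STATE $A\gets X$, $I\gets\emptyset$, and $t_x\gets1-\varepsilon$ for all $x$
\COMMENT{$A$ is the set of active tokens}
\WHILE{$A\ne\emptyset$}
\IF{some $x\in A$ has $t_x=0$}
\STATE (a) remove $x$ from $A$
\ELSIF{some $x\in A$ has $t_x=1$ or has no neighbor in $A$}
\STATE (b) add $x$ to $I$; remove $x$ and its neighbors from $A$
\ELSIF{some nonempty $A\cap X_v$ has mass less than $512p^2$}
\STATE (c) remove $A\cap X_v$ from $A$
\ELSE
\STATE (d) replace $t|_A$ by a minimizer of the potential of $\Gamma[A]$
among the vectors in $[0,1]^A$ with the same masses
\ENDIF
\ENDWHILE
\RETURN $I$
\end{algorithmic}
\end{algorithm}

\begin{proof}
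Assume $X\neq\emptyset$. Run Algorithm~\ref{alg:half} with
$p=2\varepsilon^{-2}\ln(2\Delta)$ and with $q$ so large that
$\card X^{\card X/q}\le2$. The minimizer in (d) exists by compactness, and by
Lemma~\ref{lem:nomin} it has a coordinate equal to $0$ or $1$. So each step
(d) is followed by a removal. The algorithm therefore stops after at most
$\card X$ steps of type (d). By rule (b), its output is independent.

Consider the largest of the $\rho_K$ over the components of $\Gamma[A]$. It
starts at no more than $\Delta(1-\varepsilon)^{2p}$. Removals do not increase
it. A step (d) does not increase $\Phi$, so it multiplies the largest
$\rho_K$ by at most $\card X^{1/q}$. Since $\rho_K$ is at least every entry
of $B_K$, adjacent active tokens always satisfy
\[
t_xt_y\le(2\Delta)^{1/p}(1-\varepsilon)^2
\le(1+\varepsilon^2)(1-\varepsilon)^2
\le\theta:=1-2\varepsilon+2\varepsilon^2 .
\]

Record the value of each token when it leaves $A$. The recorded values in
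$X_v$ add up to $(1-\varepsilon)\card{X_v}$. A token of $I$ contributes at
most $1$, and any other token removed in (a) or (b) contributes at most
$\theta$. Rule (c) applies to $X_v$ at most once. With $a=\card{I\cap X_v}$
we obtain
\[
(1-\varepsilon)\card{X_v}\le a+\theta(\card{X_v}-a)+512p^2 ,
\]
that is,
$2\varepsilon(1-\varepsilon)a\ge\varepsilon(1-2\varepsilon)\card{X_v}-512p^2$.
This gives the claim, because $512p^2=\Lambda\varepsilon^{-4}$.
\end{proof}

We pass to general token systems by repeated halving, in the manner of
Lov\'asz, Spencer and Vesztergombi \cite{LSV}.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Put $D=100^6$, and choose $C_0$ with $C_0\ln^2\Delta\ge3D\Lambda$ for all
$\Delta\ge3$. For a sequence of independent sets $I_j$, write
$N_v=\sum_j\card{I_j\cap X_v}$. Approximating the given distribution by one
with dyadic probabilities, we find a sequence of $2^h$ independent sets with
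$N_v\ge2^{h+1}D\Lambda$ for all $v$.

Suppose that we have $2^i$ sets, $i\ge1$, with $N_v\ge2^iD\Lambda$ for all
$v$. Split them into pairs. For each pair $I,I'$, the graph induced on the
symmetric difference $I\triangle I'$ is bipartite. Take the disjoint union of
these graphs, and let the group of $v$ consist of all copies of tokens of
$X_v$. This is a bipartite token system, since each component is a copy of a
part of a component of $\Gamma$. Apply Lemma~\ref{lem:half} to it with
$\varepsilon_i=(2^iD)^{-1/6}$.

Replace each pair by the set consisting of $I\cap I'$ and the tokens selected
from its copy of $I\triangle I'$. This set is independent, because a token of
$I\cap I'$ has no neighbor in $I\cup I'$. The contribution of the
intersections to $N_v$ is exactly halved. Also
$\Lambda\varepsilon_i^{-5}=\varepsilon_i2^iD\Lambda\le\varepsilon_iN_v$. So
the new count is at least
\[
(\tfrac12-\varepsilon_i)N_v-\Lambda\varepsilon_i^{-5}
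\ge\tfrac12(1-4\varepsilon_i)N_v .
\]
Since $\sum_{i\ge1}4\varepsilon_i<1/2$, the average $N_v/2^i$ never falls
below half of its initial value, and hence never below $D\Lambda$. We may
therefore continue until one set remains, and this set meets every group.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:graphs}]
Take the groups $X_v=\{(v,c)\mid c\in L_v\}$, and join $(u,c)$ to $(v,c)$
when $uv$ is an edge of $G$. Each component uses a single color, so this is a
token system. Let $J$ be a random independent set of $G$ containing each
vertex with probability at least $1/\chi_f(G)$, and put
$I=\bigcup_{v\in J}X_v$. If all lists have size at least
$C_0\chi_f(G)\ln^2\Delta$, Theorem~\ref{thm:round} gives a proper coloring
from the lists.
\end{proof}

This also gives a local form of the bound $\chcf(H)\le\chicf(H)\ln n+1$ of
\cite{CSS}.

\begin{corollary}
Every hypergraph satisfies $\chcf(H)=O(\chicf(H)\log^2\Delta)$ and
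$ch(H)=O(\chi(H)\log^2\Delta)$.
\end{corollary}

\begin{proof}
Fix an optimal coloring, keep the edges of $G(H)$ whose ends have different
colors, and color this graph properly from the lists. On every hyperedge,
the new coloring refines the old one.
\end{proof}

We now show that the exponent $2$ is best possible, which completes the proof
of Theorem~\ref{thm:graphs}. The disproof of the Alon--Krivelevich conjecture
is due to Yu and Yu \cite{YY}, and we claim no priority for the lower bound.
A short proof is included to keep the paper self-contained. The
Poincar\'e--Miranda theorem is applied to product measures in a similar way
in \cite{CMY}.

\begin{proposition}\label{prop:lower}
For large $\Delta$, some bipartite graph of maximum degree at most $\Delta$
has choice number $\Omega(\log^2\Delta/(\log\log\Delta)^3)$.
\end{proposition}

\begin{proof}
Let $d$ be odd and $R=\lceil\sqrt{2d\ln(2d)}\,\rceil$. Split $\{0,1\}^d$ into
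the set $A$ of vectors with a majority of zeros and its complement $B$. Join
$x\in A$ to $y\in B$ when their Hamming distance is at most $R$. Give
$x\in A$ the list $\{i\mid x_i=0\}$, and $y\in B$ the list $\{i\mid y_i=1\}$.
All lists have more than $d/2$ colors.

Suppose that there is a proper coloring from these lists. Let
$A_i\subseteq A$ and $B_i\subseteq B$ be the vertices of color $i$. For
$\pi\in[0,1]^d$, let $\Pr_\pi$ be the product measure in which coordinate $i$
equals $1$ with probability $\pi_i$. The continuous function
$\Pr_\pi(A_i)-\Pr_\pi(B_i)$ is nonnegative when $\pi_i=0$ and nonpositive
when $\pi_i=1$. By the Poincar\'e--Miranda theorem, these $d$ functions have
a common zero $\pi$. For some $i$ we then have
$\Pr_\pi(A_i)=\Pr_\pi(B_i)\ge1/(2d)$.

The Hamming distance to $A_i$ is $0$ on $A_i$ and at least $R+1$ on $B_i$. So
it is at least $(R+1)/2$ below its mean on $A_i$, or at least $(R+1)/2$ above
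its mean on $B_i$. By McDiarmid's bounded differences inequality, one of the
two sets has measure at most $\exp(-(R+1)^2/(2d))<1/(2d)$, a contradiction.

The maximum degree is at most $(d+1)^R=\exp(O(\sqrt d\log^{3/2}d))$. Taking
$d$ as large as this allows proves the claim.
\end{proof}

\section{List um-coloring hereditarily colorable hypergraphs}\label{sec:hyper}

To apply Theorem~\ref{thm:round}, we must express the unique-maximum
condition through conflicts between pairs. We shall do so by reducing to
hypergraphs of small \emph{rank} (maximum size of a hyperedge). We first show
that the neighbor graphs of such hypergraphs have large independent sets.
The proof is an encoding argument, in the spirit of \cite{PP}.

\begin{lemma}\label{lem:indep}
For every $k\ge2$ and $\delta>0$ there is $C_1$ such that the following
holds. If $H$ is hereditarily $k$-colorable, has $n$ vertices and has rank at
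most $r$, where $r\ge2$, then $G(H)$ has an independent set of size at least
$n/(C_1r^{1+\delta})$.
\end{lemma}

\begin{proof}
Replacing $H$ by many disjoint copies, we may assume that $n$ is as large as
we wish in terms of $k,\delta,r$. Fix an integer $s>k+1$ with
$(s+k+1)/(s-k-1)\le1+\delta$. Let $m$ be a positive integer, to be chosen
later, with $4srm\le n$. Call $T\subseteq V$ a \emph{pack} if it is the
disjoint union of $m$ hyperedges of $H[T]$, each of size $s$. We call these
its \emph{parts}. We claim that the number of packs is at most
\begin{equation}\label{eq:packs}
(n/m)^{(k+1)m}\bigl(2^{ks^2+1}r\bigr)^{sm}.
\end{equation}

Given a pack $T$, put $T_0=T$, and repeat the following while
$\card{T_j}>(k+1)m$. At least $m/s$ parts have more than $k$ vertices in
$T_j$. Hence a proper $k$-coloring of $H[T_j]$ has a class $I_j$ such that at
least $m/(ks)$ parts contain two vertices of $I_j$. Since the coloring is
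proper, $T_j\setminus I_j$ meets every member of
\[
\E(I_j)=\{S\in\E\mid\card{S\cap I_j}\ge2\}.
\]
Let $Y_j$ be an inclusion-minimal subset of $T_j\setminus I_j$ with this
property, and put $T_{j+1}=T_j\setminus Y_j$. A part containing two vertices
of $I_j$ equals $S\cap T$ for some $S\in\E(I_j)$, so it contains a vertex of
$Y_j$. Thus $\card{Y_j}\ge m/(ks)$, and the process has at most $ks^2$ steps.

We count the ways to undo the process. The final set has at most $(k+1)m$
vertices, which leaves at most $(en/((k+1)m))^{(k+1)m}\le(n/m)^{(k+1)m}$
choices. The sizes $\card{Y_j}$ form a sequence of positive integers with sum
at most $sm$, which leaves at most $2^{sm}$ choices. Given $T_{j+1}$, there
are at most $2^{sm}$ choices for its subset $I_j$. Given $I_j$ and
$\card{Y_j}$, there are at most $r^{\card{Y_j}}$ choices for $Y_j$. Indeed,
fix an order on $\E$, repeatedly take the first member of $\E(I_j)$ not yet
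met, and name one of its vertices that lies in $Y_j$. By minimality, this
names all of $Y_j$. Multiplying the bounds gives \eqref{eq:packs}.

Let $Z$ be a uniformly random set of $4srm$ vertices, and put
$\varepsilon=4srm/n$. A given pack lies in $Z$ with probability at most
$\varepsilon^{sm}$. By \eqref{eq:packs}, the expected number of packs in $Z$
is at most
\[
\bigl(C_2\,r^{s+k+1}\varepsilon^{s-k-1}\bigr)^m ,
\]
where $C_2\ge1$ depends only on $k$ and $s$. Since $n$ is large, we can
choose $m$ so that
$r^{-1-\delta}/(4C_2)\le\varepsilon\le r^{-1-\delta}/(2C_2)$. The expectation
is then below $1$. Fix a set $Z$ that contains no pack.

Take a maximal family of disjoint $s$-sets $Q_i\subseteq Z$, each contained
in a hyperedge $S_i$. Join distinct indices $i,j$ if $S_i$ meets $Q_j$ or
$S_j$ meets $Q_i$. This graph has average degree at most $2r-2$. If it had at
least $2rm$ vertices, Tur\'an's theorem would give $m$ pairwise nonadjacent
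indices, and the union of their sets $Q_i$ would be a pack. So the family has
fewer than $2rm$ members. Removing them from $Z$ leaves a set $Z'$ of size at
least $\varepsilon n/2$ that meets every hyperedge in fewer than $s$
vertices.

Finally, replace $Z'$ by the largest class of a proper $k$-coloring of
$H[Z']$, and do this $s$ times. Each time, every intersection with a
hyperedge that has size at least two becomes smaller. The resulting set is
independent in $G(H)$ and has at least $\varepsilon n/(2k^s)$ vertices.
\end{proof}

\begin{lemma}\label{lem:frac}
Under the hypotheses of Lemma~\ref{lem:indep},
\[
\chi_f(G(H))\le4C_1r^{1+\delta}\lceil\log_2(2\Delta)\rceil .
\]
If $k=2$, then $\chi(G(H))\le r$.
\end{lemma}

\begin{proof}
Put $h=\lceil\log_2(2\Delta)\rceil$. By linear programming duality, it is
enough to find, for any nonnegative vertex weights, an independent set
carrying a fraction $1/(4C_1r^{1+\delta}h)$ of the total. Discard the
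vertices of weight zero, and round the other weights down to powers of two.
This loses at most half of the weight. Classify the vertices by the exponent
modulo $h$, and keep the heaviest class. For each weight that remains, apply
Lemma~\ref{lem:indep} to the sub-hypergraph induced by the vertices of that
weight. In the union of the resulting sets, the weights of adjacent vertices
differ by a factor of at least $2\Delta$. Delete every vertex that has a
heavier neighbor in the union. Each vertex causes the deletion of at most
half of its own weight, so at least half of the weight of the union remains.

The second statement is Berge's theorem on balanced hypergraphs \cite{Berge},
and we recall the argument. Take an $r$-coloring maximizing the sum, over all
hyperedges, of the number of colors they contain. If a hyperedge repeats a
color $a$, it misses some color $b$. Properly recolor the sub-hypergraph
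induced by these two classes with $a$ and $b$. This hyperedge gains a color,
and the number of colors drops in no hyperedge, a contradiction.
\end{proof}

The reduction to small rank uses random levels and the local lemma, as Alon
and Smorodinsky \cite{AS} did for discs. Here a level is a position in the
vertex's own list. We use the local lemma in the following form \cite{ASp}.
Suppose that some events are determined by independent variables, that each
has probability at most $\pi$, and that each shares variables with at most
$d$ events, itself included. If $e\pi d\le1$, then all the events can be
avoided.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $h=\lceil\log_2(\Delta+1)\rceil+1$ and
$r=\lceil(k+5)\log_2(\Delta+2)\rceil$. Let $f$ be the bound on $\chi_f$ that
Lemma~\ref{lem:frac} gives for rank $r$, and put
$b=\lceil C_0f\ln^2\Delta\rceil$. We show that lists of size $hb$ suffice.
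This proves both statements, since $f=O_{k,\delta}(\log^{2+\delta}\Delta)$ in
general and $f=O(\log\Delta)$ for $k=2$. If $hb>\Delta$, a greedy proper
coloring of $G(H)$ from the lists will do. So assume that $hb\le\Delta$.

Sort each list in increasing order and cut it into $h$ consecutive blocks of
size $b$. Independently, each vertex $v$ selects a block $B_v$. It takes the
$j$th with probability $2^{-j}$ for $j<h$, and the last with probability
$2^{1-h}$. Call a hyperedge $S$ \emph{open at} the color $c$ if no $v\in S$
has $\min B_v>c$. Call the pair $(S,c)$ \emph{bad} if $S$ is open at $c$ and
more than $r$ vertices $v\in S$ have $c\in B_v$.

Fix $(S,c)$. For $v\in S$, let $\xi_v$ equal $0$ if $\min B_v>c$, equal $2$
if $c\in B_v$, and equal $1$ otherwise. If $c\notin L_v$, then $\xi_v\le1$.
If $c$ lies in block $j<h$, then selecting block $j$ is exactly as likely as
selecting a later one, so $\mathbb E\xi_v=1$. If $c$ lies in the last block,
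then $\mathbb E\xi_v\le1+1/(\Delta+1)$. Since $\card S\le\Delta+1$, we get
$\mathbb E\prod_{v\in S}\xi_v\le e$. By Markov's inequality, $(S,c)$ is bad
with probability at most $e2^{-r}\le e(\Delta+2)^{-k-5}$.

The VC-dimension of $H$ is at most $k$, since a shattered set of $k+1$
vertices would induce a sub-hypergraph containing the complete graph
$K_{k+1}$. By the Sauer--Shelah lemma, applied to a closed neighborhood in
$G(H)$, each vertex lies in at most $(\Delta+2)^k$ hyperedges. The lists of a
hyperedge contain at most $\Delta(\Delta+1)$ colors, and only these can give
bad pairs. So each event shares variables with at most $(\Delta+2)^{k+3}$
events. By the local lemma we can fix the blocks so that no pair is bad.

For each color $c$, let $H_c$ be the hypergraph on $V_c=\{v\mid c\in B_v\}$
whose hyperedges are the sets $S\cap V_c$ with $S$ open at $c$. It is
hereditarily $k$-colorable and has rank at most $r$, so
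$\chi_f(G(H_c))\le f$. The disjoint union of the graphs $G(H_c)$ is a token
system with groups $X_v=\{(v,c)\mid c\in B_v\}$. It has a random independent
set containing each token with probability at least $1/f$, and
$b/f\ge C_0\ln^2\Delta$. By Theorem~\ref{thm:round}, we can give each $v$ a
color from $B_v$ so that the vertices of each color $c$ are independent in
$G(H_c)$.

Let $c$ be the largest color in a hyperedge $S$. Then $S$ is open at $c$, so
$S\cap V_c$ is a clique of $G(H_c)$. Hence only one vertex of $S$ has color
$c$.
\end{proof}

\section{Geometric hypergraphs}\label{sec:geom}

In the plane, a single logarithm is enough. A \emph{string graph} is an
intersection graph of path-connected planar sets. Davies \cite{Davies} proved
that every finite string graph is bi-Lipschitz equivalent, with absolute
constants, to a planar graph on the same vertices. Planar graphs have
Assouad--Nagata dimension at most $2$ \cite{Bonamy,JL}, and so the same holds
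for string graphs \cite[Theorems 1.1 and 1.2]{Davies}. We need this at one
scale only.

\begin{fact}\label{fact:clusters}
There is an absolute constant $R$ such that the vertices of any finite string
graph can be partitioned into clusters, and the clusters into three classes,
as follows. Two vertices of one cluster are at distance at most $R$ in the
graph. Two vertices in different clusters of the same class are at distance
at least $3$.
\end{fact}

Theorem~\ref{thm:planar} is the case of the next statement in which $G$ is
the intersection graph of $\R$. Without lists, it follows directly from
Fact~\ref{fact:clusters} by using three disjoint palettes. With lists, we
first have to separate the lists of neighboring clusters.

\begin{theorem}\label{thm:string}
Let $H=(V,\E)$ be hereditarily $k$-colorable. Let $G$ be a string graph on
$V$, of maximum degree at most $\Delta$, in which every hyperedge of $H$ is a
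clique. Then $\chum(H)=O(k\log\Delta)$.
\end{theorem}

\begin{proof}
Apply Fact~\ref{fact:clusters} to $G$. Each cluster has at most
$N=(\Delta+1)^R$ vertices, and each closed neighborhood meets at most three
clusters. Let the lists have size $\ell=\lceil Ck\ln\Delta\rceil$, where $C$
is a large absolute constant.

Toss a fair coin for each pair consisting of a cluster and a color. A vertex
$v$ keeps $c\in L_v$ if the coin for $c$ shows heads in the cluster of $v$
and tails in every other cluster containing a neighbor of $v$. The vertex
keeps its colors independently, each with probability at least $1/8$. By
Chernoff's inequality, it keeps fewer than $\ell/16$ colors with probability
at most $e^{-\ell/64}$. This event shares coins with at most $3N(\Delta+1)$
such events. For large $C$, the local lemma gives an outcome in which every
vertex keeps at least $\ell/16>k\ln N$ colors.

By Proposition~\ref{prop:global}, for each cluster $K$ we can um-color $H[K]$
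from the kept lists. Adjacent vertices in different clusters have disjoint
kept lists. So the vertices that carry the largest color of a hyperedge $S$
all lie in one cluster $K$. That color is also the largest in $S\cap K$, and
therefore it appears once.
\end{proof}

For $\Delta\ge k^2$, the order $k\log\Delta$ in Theorem~\ref{thm:string} is
optimal: use Proposition~\ref{prop:holes} with $n=\Delta+1$ and $G$ complete.

\begin{corollary}
Let $\R$ be a finite family of planar regions, each meeting at most $\Delta$
others.

(i) If $\R$ consists of Jordan regions and any $m$ of them have union
complexity $O(m)$, then $\chum(H(\R))=O(\log\Delta)$. This holds, in
particular, for discs and pseudo-discs.

(ii) If $\R$ consists of axis-parallel rectangles, then
$\chum(H(\R))=O(\log^2\Delta)$.
\end{corollary}

\begin{proof}
In (i), the hypergraph is hereditarily $O(1)$-colorable \cite{smoro}. For
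(ii), note that the proof of Theorem~\ref{thm:string} uses colorability only
inside clusters. Any $N$ rectangles induce an $O(\log N)$-colorable
hypergraph \cite{smoro}, so we may take $k=O(\log\Delta)$ there.
\end{proof}

Part (i) is tight, since $\Delta+1$ discs may need $\Omega(\log\Delta)$
colors even in a cf-coloring without lists \cite{ELRS}.

\begin{remark}
One cannot replace $\Delta$ by the largest number of regions that cover a
point. Take concentric discs $D_1\subset\dots\subset D_r$ of nearly equal
radii. Give them lists of size $r$, with all colors of $D_i$ larger than all
colors of $D_{i+1}$. Add $r^r$ small disjoint discs, each crossing all $r$
circles. As their lists, use all the ways of picking one color from the list
of each $D_i$. No point is covered more than $r+1$ times. In any coloring
from these lists, the list of some small disc consists of the colors given to
$D_1,\dots,D_r$, so this disc repeats the color of some $D_i$. At a point of
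the small disc in $D_i\setminus D_{i-1}$, where $D_0=\emptyset$, the maximum
is not unique. Thus $\chum>r$.
\end{remark}

\section{Open problems}

Three questions remain.
\begin{itemize}
\item Is $\chum(H)=O(k\log^2\Delta)$ for every hereditarily $k$-colorable
hypergraph? For fixed $k$, our results place the optimal exponent between $2$
and $5$, and between $2$ and $4$ when $k=2$. The constant in our proof of
Theorem~\ref{thm:main} is not polynomial in $k$.
\item Can the gap of $(\log\log\Delta)^3$ between Theorem~\ref{thm:graphs}
and Proposition~\ref{prop:lower} be closed?
\item Can the independent set in Theorem~\ref{thm:round} be found in
polynomial time, given the distribution? We have used step (d) of
Algorithm~\ref{alg:half} only as an existence argument.
\end{itemize}

\end{document}
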